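\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\D}{\mathbf D}
\newcommand{\Dc}{\mathbf D^b_{\mathrm{coh}}}
\newcommand{\DD}{\mathbb D}
\newcommand{\CC}{\mathbb C}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\co}{\mathcal O}
\newcommand{\cx}{\mathcal X}
\newcommand{\cy}{\mathcal Y}
\newcommand{\cn}{\mathcal N}
\newcommand{\cg}{\mathcal G}
\newcommand{\ch}{\mathcal H}
\newcommand{\fs}{\mathfrak S}
\newcommand{\oo}{\otimes}
\newcommand{\la}{\longrightarrow}
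\newcommand{\St}{\mathrm{St}}
\newcommand{\HHom}{\mathcal H\mathrm{om}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator*{\hocolim}{hocolim}
\newenvironment{rlist}{\begin{enumerate}[\upshape (i)]}{\end{enumerate}}

\begin{document}

\title[Grothendieck duality for non-separated stacks]{Grothendieck duality for non-separated stacks and the Steinberg complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a proper morphism $f$, Grothendieck duality identifies the right adjoint $f^\times$ of the pushforward with the twisted inverse image $f^!$. An example of Neeman shows that this fails for non-separated stacks, and these include the moduli stacks with strictly semistable objects. We prove the statement that replaces it. There is a canonical complex $\fs$ of finite Tor-dimension with $f^\times\cong\fs\oo f^!$. If $f$ is a good moduli space, in any characteristic, the fibres of $\fs$ are lines at the polystable points and vanish elsewhere. For the stacks of geometric invariant theory over $\CC$, and for torus quotients over any field, we compute $\fs$: it is a Steinberg complex, assembled from the attracting loci of one-parameter subgroups. This gives Serre duality on moduli stacks of semistable objects, and a formula for the dualizing complex of an arbitrary finitely generated ring of invariants of a complex reductive group.
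\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Executive summary}

Two functors compete in duality theory. The functor $f^\times$, right adjoint to $Rf_*$, is the one that duality statements need, but its definition is global. The functor $f^!$ is local and can be computed. The main theorem of the subject says that they agree when $f$ is proper.

Neeman \cite{Neeman} developed the theory for algebraic stacks, with morphisms assumed concentrated and separated. Together these hypotheses force the relative stabilizers to be finite \cite[Proposition~1.6]{Neeman}. He showed that the formalism breaks down for the quotient map $[\mathbb A^2/\gm]\to\mathbb A^1$, with weights $-1$ and $1$, and he left open whether any theory could accommodate such maps \cite[Remark~1.5 and Example~A.2]{Neeman}.

This example is the simplest good moduli space that identifies two orbits. The same thing happens on a moduli stack of semistable sheaves or quiver representations as soon as some object is not polystable. Pushforward to the moduli space is exact and preserves coherence, so one wants a duality theorem for it. In this article we prove one. It has the form
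\[
f^\times\;\cong\;\fs\oo f^!,\qquad\quad
\DD_Y f_*F\;\cong\; f_*(\fs\oo\DD_XF),
\]
where $\DD$ is the duality functor of the dualizing complex. That some such $\fs$ exists is fairly formal. The substance is that it can be determined.
\begin{rlist}
\item For a good moduli space, in any characteristic, $\fs$ lives on the polystable locus, which is only a constructible set. Its fibre at a polystable point $x$ is a line in degree $-\dim\Aut(x)$.
\item For a GIT stack, $\fs$ is an explicit alternating combination of local cohomology complexes along attracting loci, averaged over flag varieties. No smoothness, normality, stability or genericity is assumed.
\item Over $\CC$, the complex that represents Serre duality underlies a complex of regular holonomic $\mathcal D$-modules, given by a topological formula.
\end{rlist}

We remove the hypothesis that morphisms are separated, but not the hypothesis that they are concentrated. In particular wild stabilizers, and non-linearly reductive groups in positive characteristic, are not treated. For a good moduli space that does not come from GIT, the formula in (ii) is proved only \'etale locally.

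\section{Introduction}\label{S:intro}

\begin{notation}\label{N:main}
We fix a separated noetherian scheme $S$ with a dualizing complex, for instance the spectrum of a field or of $\mathbb Z$. A \emph{stack} is an algebraic stack of finite type over $S$ with affine diagonal. We write $\D(X)$ for $\D_{\mathrm{qc}}(X)$, and all functors are derived. The \emph{fibre} of a complex at a point is its derived pullback to a field representing the point.

Every stack has a dualizing complex $\omega_X$; see Reminder~\ref{R:omega}. We put $\DD_X=\HHom(-,\omega_X)$, and $f^!=\DD_Xf^*\DD_Y$ on $\Dc(Y)$. For separated maps of schemes this is the usual $f^!$. A morphism $f:X\to Y$ is \emph{quasi-proper} if it is concentrated \cite[Definition~2.4]{HR} and $f_*$ takes $\Dc(X)$ to $\Dc(Y)$. For any concentrated $f$ we define
\[
\fs_f=\HHom(\omega_X,f^\times\omega_Y).
\]
\end{notation}

\begin{theorem}\label{T:formal}
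Let $f:X\to Y$ be quasi-proper.
\begin{rlist}
\item The complex $\fs_f$ has finite Tor-dimension, and $f^\times\omega_Y\cong\fs_f\oo\omega_X$.
\item For $M\in\Dc(Y)$ and $F\in\Dc(X)$ there are natural isomorphisms
\[
f^\times M\cong\fs_f\oo f^!M,\qquad \DD_Yf_*F\cong f_*(\fs_f\oo\DD_XF).
\]
\item If $g:Y\to Z$ is quasi-proper then $\fs_{gf}\cong\fs_f\oo f^*\fs_g$. If $f$ is finite, or is a proper map of algebraic spaces, then $\fs_f\cong\co_X$.
\item Suppose we are given a $2$-commutative square
\[
\begin{CD}X'@>u>>X\\@Vf'VV@VVfV\\Y'@>v>>Y\end{CD}
\]
Assume either that $u$ and $v$ are closed immersions, or that the square is $2$-cartesian with $v$ smooth and quasi-affine. Then $\fs_{f'}\cong u^*\fs_f$.
\item If $f$ has finite Tor-dimension, and $\D(X)$ and $\D(Y)$ are compactly generated, then $f^\times E\cong\fs_f\oo f^!\co_Y\oo f^*E$ for all $E$ in the unbounded category $\D(Y)$.
\end{rlist}
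\end{theorem}

Now let $\pi:X\to Y$ be a good moduli space \cite{Alper}. Each fibre of $\pi$ has exactly one closed point, and we call these points of $X$ \emph{polystable}.

\begin{theorem}\label{T:gms}
A good moduli space $\pi:X\to Y$ is quasi-proper, and $\fs_\pi$ has the following properties.
\begin{rlist}
\item If $x$ is not polystable, the fibre of $\fs_\pi$ at $x$ is zero.
\item If $x$ is polystable, the restriction of $\fs_\pi$ to the residual gerbe $\cg_x$ is the inverse of the dualizing complex of $\cg_x$ over $\kappa(\pi(x))$. It is a line bundle in degree $-\dim\Aut(x)$.
\item If $Y$ is affine, the formation of $\fs_\pi$ commutes with every finite type affine base change, flat or not.
\end{rlist}
\end{theorem}

\begin{corollary}[Serre duality]\label{C:serre}
Suppose $S$ is the spectrum of a field, and $X$ has a proper good moduli space. For $F\in\Dc(X)$ there are natural isomorphisms
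\[
H^i(X,F)^*\cong\Ext^{-i}_X(F,\fs_\pi\oo\omega_X).
\]
If $X$ has a point that is not polystable, then $\fs_\pi\oo\omega_X$ is not coherent.
\end{corollary}

Fibres alone do not determine a complex that is not coherent. Our main theorem determines $\fs_\pi$ itself, and to state it we need a construction.

\begin{construction}\label{C:St}
We work over a field $k$, in one of two settings.
\begin{enumerate}[(A)]
\item $k=\CC$ and $G$ is a connected reductive group.
\item $k$ is arbitrary and $G$ is a split torus.
\end{enumerate}
Let $V$ be a finite-dimensional representation of $G$. To keep track of gradings we allow a split torus $Q$ to act linearly on $V$, commuting with $G$. Put $\cx=[V/G\times Q]$.

Choose a maximal torus $T\subset G$ and a dominant chamber in $X_*(T)\oo\mathbb R$; in setting (B) this chamber is the whole space. Subdivide it into a finite fan $\Sigma$ of strictly convex rational cones, so that each root and each weight of $V$ has constant sign ($+$, $0$ or $-$) on the relative interior of each cone. For $\sigma\in\Sigma$ pick a cocharacter $\lambda$ in the relative interior. Let $P_\sigma\subset G$ be the parabolic subgroup, and $V_\sigma\subset V$ the subspace, on which the weights of $\lambda$ are $\geq0$. The map
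\[
q_\sigma:[V_\sigma/P_\sigma\times Q]\la\cx
\]
is proper and representable. Let $\ch_\sigma\in\D(\cx)$ be its relative de Rham homology. Concretely,
\begin{equation}\label{E:H}
\ch_\sigma=p_*\big(\Omega^\bullet_p\oo\Gamma_{V_\sigma}\co\big)[2\dim G/P_\sigma],
\end{equation}
where $\Gamma_{V_\sigma}$ is local cohomology and $p:[V/P_\sigma\times Q]\to\cx$ is the projection. In setting (B) this is just $\Gamma_{V_\sigma}\co$. If $\tau$ is a face of $\sigma$ then $q_\sigma$ factors through $q_\tau$, which gives a map $\ch_\sigma\to\ch_\tau$; see Reminder~\ref{R:Dmod}. For the zero cone we have $\ch_0=\co$. The \emph{Steinberg complex} is
\[
\St_V=\Cone\Big(\hocolim_{\sigma\neq0}\ch_\sigma\la\co_\cx\Big).
\]
It has a finite filtration whose graded pieces are the $\ch_\sigma[\dim\sigma]$, $\sigma\in\Sigma$. Its formation is compatible with restricting $Q$ to a subtorus.
\end{construction}

\begin{theorem}\label{T:main}
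Assume we are in setting {\upshape(A)} or {\upshape(B)}.
\begin{rlist}
\item Let $\Spec R\subset V$ be a $G$-stable closed subscheme, and let $\pi:[\Spec R/G]\to\Spec R^G$ be the quotient map. Then $\fs_\pi$ is the restriction of $\St_V$.
\item Let $R=\bigoplus_{n\geq0}R_n$ be a finitely generated graded algebra with $G$-action, and let $\pi:X=[(\Proj R)^{\mathrm{ss}}/G]\to\Proj R^G$ be the GIT quotient. Pass to a Veronese subring, so that $R^G$ is generated over $R_0^G$ by $R_1^G$. Choose a graded representation $V^*\subset R$ that generates $R$. Then $\fs_\pi$ is the restriction of $\St_V$ along the resulting immersion $X\to[V/G\times\gm]$.
\end{rlist}
\end{theorem}

\begin{corollary}\label{C:inv}
Let $R$ be as in Theorem~\ref{T:main}{\upshape(i)}, and let $M$ be a finitely generated equivariant $R$-module. Write $\omega_R$ and $\omega_{R^G}$ for the dualizing complexes. Then
\[
\RHom_{R^G}(M^G,\omega_{R^G})\cong\big(\St_V\oo\RHom_R(M,\omega_R)\big)^G[-\dim G].
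\]
In particular $\omega_{R^G}\cong(\St_V\oo\omega_R)^G[-\dim G]$.
\end{corollary}

\begin{remark}
Over an algebraically closed field, every good moduli space is \'etale locally of the form $[\Spec R/G_x]\to\Spec R^{G_x}$ with $G_x$ linearly reductive \cite[Theorem~4.12]{AHR}. Over $\CC$ we may induce from $G_x$ to $\mathrm{GL}_n$, which puts us in setting (A). In positive characteristic the identity component of $G_x$ is diagonalizable, so a finite \'etale cover of the stack is in setting (B), and Theorem~\ref{T:formal}(iii) applies. Thus Theorem~\ref{T:main} computes $\fs_\pi$ locally in both cases.
\end{remark}

Over $\CC$ there is also a global formula, less explicit but valid without any moduli space. Let $\mathbf w_X$ be the dualizing complex in the category of $\mathcal D$-modules, $\Delta:X\to X\times X$ the diagonal, and $p_2$ the second projection.

\begin{theorem}\label{T:top}
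Let $S=\Spec\CC$, and let $a:X\to S$ be quasi-proper. Then $a^\times\CC\cong\fs_a\oo\omega_X$ is the complex of $\co_X$-modules underlying the complex of right $\mathcal D$-modules $p_{2!}\Delta_*\mathbf w_X$. The latter has regular holonomic cohomology.
\end{theorem}

\begin{remark}[Earlier work]
For separated stacks see Nironi \cite{Nironi} and Neeman \cite{Neeman}. The closest result that we know of in the non-separated case is due to Noden \cite{Noden}. He studies the Serre functor of an affine quotient stack with a unique closed orbit, by means of local cohomology at that orbit. This corresponds to $Y$ being a point, where the polystable locus is closed. The difficulty in general is that this locus is not even locally closed, and that the stabilizers jump along it.

The shape of $\St_V$ has two sources. Van den Bergh \cite{VdB91,VdB99} resolved the local cohomology of the nullcone by $\mathcal D$-modules indexed by the spherical building, using the subspaces on which $\lambda$ has \emph{positive} weights. Beraldo \cite{Beraldo} introduced a Steinberg $\mathcal D$-module on the stack of local systems, and showed that its fibres are lines at the semisimple points and vanish elsewhere. We have borrowed his name. Theorem~\ref{T:main} shows that a complex of this kind is the correction term in Grothendieck duality on every GIT stack. Corollary~\ref{C:inv} extends the descriptions of the canonical module given by Stanley \cite{Stanley} for tori and by Knop \cite{Knop} for normal rings.

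Theorem~\ref{T:formal} rests on Foxby's equivalence and on the method of \cite[Section~5]{Neeman}. Theorem~\ref{T:top} is a short deduction from the formalism of Drinfeld and Gaitsgory \cite{DG}. The $\mathcal D$-module in it is the one that Gaitsgory \cite{Gaitsgory} uses to compare the two pushforwards on a ``mock-proper'' stack.
\end{remark}

The proof of Theorem~\ref{T:main} does not construct a trace map by hand. In the linear case we show that the two sides have the same local cohomology along the nullcone, by a convexity argument in the symmetric space of $G$. We then show that both belong to a class of graded complexes which are determined by that local cohomology. The general case follows by restriction.

\section{Notation and reminders}

\begin{reminder}\label{R:omega}
Dualizing complexes have no negative self-extensions, so those on the smooth charts of a stack glue; see for example \cite[Section~2]{AB}. We normalize $\omega_X$ by starting from the fixed dualizing complex of $S$. Duality for schemes and algebraic spaces then gives the following.
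\begin{rlist}
\item If $p:X'\to X$ is smooth of relative dimension $e$, then $\omega_{X'}\cong p^*\omega_X\oo\det(\mathbb L_p)[e]$.
\item If $g:X'\to X$ is finite, or is a proper map of algebraic spaces, then $\omega_{X'}\cong g^\times\omega_X$.
\end{rlist}
The construction commutes with localizing an affine base.
\end{reminder}

\begin{reminder}\label{R:facts}
We will use four standard facts.
\begin{rlist}
\item If $f$ is concentrated, then $f_*$ satisfies the projection formula and flat base change, and $f^\times$ exists and preserves $\D^+$. Moreover
\[
f_*\HHom(F,f^\times E)\cong\HHom(f_*F,E),\qquad \HHom(f^*M,f^\times E)\cong f^\times\HHom(M,E).
\]
See \cite[Section~2 and Lemma~5.3]{Neeman}; the last isomorphism is adjoint to the projection formula.
\item Let $P\in\D^-_{\mathrm{coh}}(X)$ and $E\in\D^+(X)$. Then $\HHom(P,E)$ commutes with flat pullback. If $N$ has finite Tor-dimension, the natural map $N\oo\HHom(P,E)\to\HHom(P,N\oo E)$ is an isomorphism.
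\item The category $\D^+(X)$ is the bounded-below derived category of quasi-coherent sheaves \cite[Theorem~C.1]{HNR}. If $C\in\D^+(X)$ and $\Hom(F,C[n])=0$ for all $n$ and all coherent sheaves $F$, then $C=0$. Indeed, the lowest nonzero cohomology sheaf of $C$ would have a nonzero coherent subsheaf.
\item (Foxby's equivalence; see \cite[Section~3]{AF} and \cite{CFH}.) Over a noetherian ring with dualizing complex $\omega$, the adjoint functors $\omega\oo-$ and $\RHom(\omega,-)$ are inverse equivalences between the complexes of finite Tor-dimension and the complexes of finite injective dimension.
\end{rlist}
\end{reminder}

\section{Base change and the complex $\fs_f$}

Throughout this section $f:X\to Y$ is quasi-proper.

\begin{lemma}\label{L:bc}
Let $v:Y'\to Y$ be a flat, quasi-affine morphism with $Y'$ noetherian. Write $f':X'\to Y'$ and $u:X'\to X$ for the pullbacks. For $E\in\D^+(Y)$ the base-change map $\Phi:u^*f^\times E\to f'^\times v^*E$ is an isomorphism.
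\end{lemma}

\begin{proof}
Let $F$ be a coherent sheaf on $X$. By Reminder~\ref{R:facts}(i) and (ii), the map $f'_*\HHom(u^*F,\Phi)$ is identified with the natural map
\[
v^*\HHom(f_*F,E)\la\HHom(v^*f_*F,v^*E).
\]
The required commutativity is the diagram in the proof of \cite[Lemma~5.20]{Neeman}, taken from \cite[Lemma~4.6.5]{Lipman}. This map is an isomorphism because $f_*F\in\Dc(Y)$. Hence the cone $C$ of $\Phi$ satisfies $\Hom(F,u_*C[n])=0$ for all $F$ and $n$, and $u_*C=0$ by Reminder~\ref{R:facts}(iii). Pushforward along a quasi-affine map is conservative \cite[Corollary~2.8]{HR}, so $C=0$.
\end{proof}

\begin{corollary}\label{C:bc}
In Lemma~\ref{L:bc}, suppose that $v$ is smooth, or that it is a localization of affine schemes and $Y'$ is given the dualizing complex $v^*\omega_Y$. Then $\fs_{f'}\cong u^*\fs_f$.
\end{corollary}

\begin{proof}
There is an invertible complex $L$ on $Y'$ with $\omega_{Y'}\cong v^*\omega_Y\oo L$ and $\omega_{X'}\cong u^*\omega_X\oo f'^*L$. Lemma~\ref{L:bc} gives $f'^\times\omega_{Y'}\cong u^*f^\times\omega_Y\oo f'^*L$. Now use Reminder~\ref{R:facts}(ii).
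\end{proof}

\begin{lemma}\label{L:chi}
If $N\in\D(Y)$ has finite Tor-dimension and $E\in\D^+(Y)$, then the natural map $\chi:f^*N\oo f^\times E\to f^\times(N\oo E)$ is an isomorphism.
\end{lemma}

\begin{proof}
Both sides are bounded below, so it suffices to check after applying $f_*\HHom(F,-)$ with $F$ coherent. The source becomes
\[
f_*\big(f^*N\oo\HHom(F,f^\times E)\big)\cong N\oo\HHom(f_*F,E),
\]
and the target becomes $\HHom(f_*F,N\oo E)$. By definition $\chi$ is adjoint to $N$ tensored with the counit $f_*f^\times E\to E$. So the resulting map is the one in Reminder~\ref{R:facts}(ii), and it is an isomorphism.
\end{proof}

\begin{lemma}\label{L:inj}
Smooth locally on $X$, the complex $f^\times\omega_Y$ has finite injective dimension.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:bc} we may replace $Y$ by a smooth affine cover; from here on we use only that $f$ is concentrated. Now $\omega_Y$ is a bounded complex of injectives. Therefore
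\[
\Ext^i_X(F,f^\times\omega_Y)=\Ext^i_Y(f_*F,\omega_Y)
\]
vanishes for $i\gg0$, uniformly in the quasi-coherent sheaf $F$. It follows that $f^\times\omega_Y$ is represented by a bounded complex of injective quasi-coherent sheaves.

Let $I$ be such an injective, and let $p:U\to X$ be a smooth cover by an affine scheme. Embed $p^*I$ in an injective module $J$. The map $I\to p_*J$ is a monomorphism, hence split. Thus $p^*I$ is a direct summand of $p^*p_*J\cong r_{2*}r_1^*J$, where $r_1,r_2:U\times_XU\to U$ are smooth maps of affine schemes. Smooth pullback preserves finiteness of injective dimension \cite{Foxby}, and restriction of scalars along a flat map preserves injectives. Hence $p^*I$ has finite injective dimension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:formal}]
Part (i) asserts that $\fs_f$ has finite Tor-dimension and that the evaluation map $\fs_f\oo\omega_X\to f^\times\omega_Y$ is an isomorphism. Both are smooth-local statements, and they follow from Lemma~\ref{L:inj} and Foxby's equivalence.

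For $P\in\D^-_{\mathrm{coh}}(X)$ we deduce from (i) and Reminder~\ref{R:facts}(ii) that
\[
\fs_f\oo\DD_XP\cong\HHom(P,f^\times\omega_Y).
\]
Taking $P=F$ and applying $f_*$ gives the second isomorphism of (ii). Taking $P=f^*\DD_YM$ gives
\[
\fs_f\oo f^!M\cong f^\times\HHom(\DD_YM,\omega_Y)\cong f^\times M,
\]
which is the first.

By (i) and Lemma~\ref{L:chi},
\[
(gf)^\times\omega_Z\cong f^\times(\fs_g\oo\omega_Y)\cong f^*\fs_g\oo\fs_f\oo\omega_X.
\]
Applying $\HHom(\omega_X,-)$ and Foxby's equivalence proves the formula in (iii). The last sentence of (iii) is Reminder~\ref{R:omega}(ii).

The smooth case of (iv) is Corollary~\ref{C:bc}. If $u$ and $v$ are closed immersions then $f'$ is quasi-proper, and (iii) gives $\fs_{f'}\cong\fs_{vf'}\cong\fs_{fu}\cong u^*\fs_f$.

Under the hypotheses of (v) we have $f^\times E\cong f^*E\oo f^\times\co_Y$ for all $E$, by \cite[Corollary~5.18]{Neeman}. Now apply (ii) with $M=\co_Y$.
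\end{proof}

\section{Good moduli spaces}

\begin{proof}[Proof of Theorem~\ref{T:gms}]
Good moduli spaces are stable under base change. Their pushforward preserves coherent sheaves, and has no higher direct images since the diagonal is affine \cite[Remark~3.5, Proposition~4.7 and Theorem~4.16]{Alper}. So $\pi$ and all its pullbacks are quasi-proper. A finite type map of affine schemes is a closed immersion followed by a smooth affine map, and therefore (iii) follows from Theorem~\ref{T:formal}(iv).

For (i) and (ii) let $y=\pi(x)$. We pass to an affine \'etale neighbourhood of $y$, then to the reduced closure of $y$, and then to its generic point. By Theorem~\ref{T:formal}(iv) and Corollary~\ref{C:bc}, this reduces us to the case $S=Y=\Spec K$ with $K$ a field. Let $x_0$ be the unique closed point of $X$, and $\mathcal J$ the ideal of its residual gerbe $\cg$.

Put $I=\pi^\times K$. Since $\Gamma(X,-)$ is exact, $I$ is an injective quasi-coherent sheaf, and
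\[
\Hom(F,I)=\Gamma(X,F)^*.
\]
Let $F\subset I$ be coherent. The subspaces $\Gamma(X,\mathcal J^nF)$ of the finite-dimensional space $\Gamma(X,F)$ decrease with $n$. A section in all of them vanishes near $x_0$, by Krull's intersection theorem on a smooth chart. Every nonempty closed subset of $X$ contains $x_0$, so the section is zero. Hence $\Gamma(X,\mathcal J^nF)=0$ for some $n$. Then $\Hom(\mathcal J^nF,I)=0$, and since $\mathcal J^nF\subset I$ we conclude that $\mathcal J^nF=0$. Thus $I$ vanishes away from $x_0$, and so does $\fs_\pi=\HHom(\omega_X,I)$. This proves (i).

By Theorem~\ref{T:formal}(iv), the restriction of $\fs_\pi$ to $\cg$ is $\fs_c$, for $c:\cg\to\Spec K$. The map $K=\Gamma(X,\co_X)\to\Gamma(\cg,\co_\cg)$ is surjective, so $\cg$ is a gerbe over $K$. In particular it is smooth, of dimension $-\dim\Aut(x_0)$. Coherent sheaves on $\cg$ are vector bundles and have no higher cohomology. They therefore form a semisimple category, in which $\co_\cg$ is simple with endomorphism ring $K$. Consequently $\Hom(F,\co_\cg)=\Gamma(\cg,F)^*$, that is $c^\times K\cong\co_\cg$. Hence $\fs_c\cong\omega_\cg^{-1}$, which proves (ii).
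\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:serre}]
Let $a$ be the structure map of $X$. Theorem~\ref{T:formal}(iii) gives $\fs_a\cong\fs_\pi$, and the duality is Theorem~\ref{T:formal}(i) for $a$. If $\fs_\pi\oo\omega_X$ is coherent, then $\fs_\pi$ has coherent cohomology and finite Tor-dimension, so it is perfect. The Euler characteristic of its fibres is then locally constant. It equals $\pm1$ at the polystable points and $0$ at the others, and every point specializes to a polystable one. So all points are polystable.
\end{proof}

\section{A lemma on convex functions}

In this section we are in setting (A). Let $K\subset G$ be a maximal compact subgroup containing the maximal compact subgroup of $T$, so that $X_*(T)\oo\mathbb R\subset i\mathfrak k$. Choose $K$-invariant inner products on $V$ and on $i\mathfrak k$, and let $\mathbb S\subset i\mathfrak k$ be the unit sphere. For $v\in V$ put
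\[
\Delta_v=\{\xi\in\mathbb S\mid e^{-s\xi}v\text{ is bounded for }s\geq0\}.
\]
The function used in the next proof is that of Kempf and Ness \cite{KN}.

\begin{lemma}\label{L:convex}
If $v\neq0$ and $0\in\overline{Gv}$, then $\Delta_v$ has the \v Cech cohomology of a point.
\end{lemma}

\begin{proof}
Let $M=K\backslash G$ be the symmetric space, and let $\varphi(Kg)=\|gv\|^2$. The geodesics of $M$ are the curves $s\mapsto Ke^{s\xi}g$ with $\xi\in i\mathfrak k$. Along each of them $\varphi$ is a positive combination of exponentials, so $\varphi$ is convex. It is positive and has infimum $0$, hence it has no critical point. Put $c=\|v\|^2$ and $C=\{\varphi\leq c\}$.

Consider the vector field $\nabla\varphi/|\nabla\varphi|^2$. Along its integral curves $\varphi$ increases at unit speed, and by convexity $|\nabla\varphi|$ does not decrease. The curves thus have bounded speed in forward time, and the flow exists for all positive times. It preserves $M\setminus C$, and at time $c$ it carries all of $M$ into $M\setminus C$. The inclusion $M\setminus C\to M$ is therefore a homotopy equivalence. By Alexander duality,
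\[
H^j_c(C)\cong H_{\dim M-j}(M,M\setminus C)=0\qquad\text{for all }j.
\]

Identify $i\mathfrak k$ with $M$ by $\xi\mapsto Ke^{-\xi}$. Then $C$ is closed and star-shaped about the origin. A convex function on $[0,\infty)$ is bounded above exactly when it never exceeds its initial value. Hence the intersection of the nested closed sets $tC$, $0<t\leq1$, is the infinite cone over $\Delta_v$. Each $tC$ is homeomorphic to $C$, so by continuity this cone has no compactly supported cohomology. But its $H_c^j$ is the reduced \v Cech cohomology $\widetilde H^{j-1}(\Delta_v)$.
\end{proof}

\begin{lemma}\label{L:hocolim}
Let $F_\sigma(v)=\{gP_\sigma\mid g^{-1}v\in V_\sigma\}$ be the fibre of $q_\sigma$ over $v$. The homotopy colimit of the spaces $F_\sigma(v)$, over the nonzero $\sigma\in\Sigma$, is homeomorphic to $\Delta_v$.
\end{lemma}

\begin{proof}
The nerve of the poset of nonzero faces of $\sigma$ is the barycentric subdivision of the closed cell $\sigma\cap\mathbb S$. So the standard model of the homotopy colimit is obtained by gluing the compact spaces $F_\sigma(v)\times(\sigma\cap\mathbb S)$ along faces.

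We have $G/P_\sigma=K/K_\sigma$, where $K_\sigma=K\cap P_\sigma$ fixes $\sigma$ pointwise and is the full stabilizer in $K$ of each point of its relative interior. Every $\xi\in\mathbb S$ is $\mathrm{Ad}(g)\lambda$ for some $g\in K$ and a unique dominant $\lambda$. If $\lambda$ lies in the relative interior of $\sigma$, then $\xi\in\Delta_v$ if and only if $g^{-1}v\in V_\sigma$. Therefore $(gK_\sigma,\lambda)\mapsto\mathrm{Ad}(g)\lambda$ is a continuous bijection from the compact glued space to $\Delta_v$.
\end{proof}

\section{The Steinberg complex computes $\fs$}

We keep the notation of Construction~\ref{C:St}. Until Proposition~\ref{P:linear} is proved, we assume that $Q$ contains a subgroup $\gm$ acting on $V$ by scalars. \emph{Degree} refers to the resulting grading, in which linear forms have degree one. Let $A=k[V]$, let $\mathfrak m\subset A^G$ be the ideal of invariants of positive degree, and let $\cn\subset V$ be the nullcone, defined by $\mathfrak m$. We study the map
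\[
f:\cx=[V/G\times Q]\la\cy=[\Spec A^G/Q].
\]
It is quasi-proper, because taking $G$-invariants is exact and preserves finite generation.

\begin{reminder}\label{R:Dmod}
In setting (A) we use left $\mathcal D$-modules on smooth stacks, with pullback normalized to agree with pullback of $\co$-modules. See \cite{HTT}, and \cite[Sections~5--7]{DG} for stacks and for the enhancement in which homotopy colimits are formed. For $q$ proper and representable, $q^*$ has a left adjoint $q_+$, and $\ch_\sigma=q_{\sigma+}\co$. This object corepresents the derived flat sections of $q_\sigma^*(-)$, which makes it functorial in $\sigma$.

For a closed immersion, $q_+\co$ is local cohomology. For a smooth proper map $p$ of relative dimension $e$ we have $p_+=p_*(\Omega_p^\bullet\oo-)[2e]$. Together these give \eqref{E:H}. The complex $\ch_\sigma$ is bounded and regular holonomic. By base change and the Riemann--Hilbert correspondence, its fibre at $v\in V(\CC)$ is the complex of singular chains on $F_\sigma(v)$, naturally in $\sigma$.

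In setting (B) no $\mathcal D$-modules are needed. The maps $\ch_\sigma\to\ch_\tau$ come from the inclusions of supports $V_\sigma\subset V_\tau$.
\end{reminder}

\begin{lemma}\label{L:null}
There is an isomorphism $\Gamma_\cn\St_V\cong\Gamma_0\co[\dim G]$ in $\D(\cx)$.
\end{lemma}

\begin{proof}
Suppose we are in setting (A). By Lemma~\ref{L:hocolim}, the fibre of $\St_V$ at $v$ is the reduced chain complex of $\Delta_v$, shifted by one. That lemma also shows that $\Delta_v$ has the homotopy type of a finite complex, so its \v Cech and singular cohomologies agree. By Lemma~\ref{L:convex} the fibre vanishes for $v\in\cn\setminus\{0\}$. A nonzero holonomic complex has a nonzero fibre at some closed point. Hence $\Gamma_\cn\St_V$ vanishes away from the origin, and equals $\Gamma_0\St_V$.

At the origin $\Delta_0=\mathbb S$ is a sphere of dimension $\dim G-1$, so the fibre is $\CC[\dim G]$. It is a $\mathcal D$-module on the classifying stack of the connected group $G\times Q$, so this group acts trivially on it. Kashiwara's lemma now gives $\Gamma_0\St_V\cong\Gamma_0\co[\dim G]$.

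Next suppose we are in setting (B), and let $v$ be a point of $V$ with values in any field $\kappa$. The fibre of $\Gamma_{V_\sigma}\co$ at $v$ is $\kappa$ if $v\in V_\sigma$, and zero otherwise. So the fibre of $\St_V$ is the shifted reduced chain complex of the intersection of the unit sphere with the convex cone
\[
C_v=\{\lambda\mid\langle\lambda,\chi\rangle\geq0\text{ for all weights }\chi\text{ with }v_\chi\neq0\}.
\]
If $v\in\cn\setminus\{0\}$, the Hilbert--Mumford criterion provides a $\lambda$ for which all these inequalities are strict. Then $C_v$ is not a linear subspace, and its intersection with the sphere is contractible. A complex on a noetherian scheme is zero if all its fibres are \cite[Lemma~2.12]{Neeman92}. Hence again $\Gamma_\cn\St_V=\Gamma_0\St_V$. Finally $\Gamma_0$ takes $\sigma\mapsto\ch_\sigma$ to the constant diagram $\Gamma_0\co$, indexed by the cells of a sphere of dimension $\dim G-1$.
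\end{proof}

\begin{defin}
An object $C\in\D(\cx)$ is \emph{degree-bounded} if, for every finite-dimensional representation $E$ of $G$, the degrees occurring in the total cohomology of $(E\oo C)^G$ are bounded below. Such objects form a triangulated subcategory.
\end{defin}

\begin{lemma}\label{L:bounded}
The complex $\St_V$ is degree-bounded.
\end{lemma}

\begin{proof}
It suffices to treat each $\ch_\sigma$. Let $\lambda$ be a cocharacter in the relative interior of $\sigma$. Write $V=V_\sigma\oplus V'$, where $V'$ is the sum of the negative weight spaces of $\lambda$, and put $c=\dim V'$. The only cohomology of $\Gamma_{V_\sigma}\co$ is
\[
H^c=\Sym(V_\sigma^*)\oo\Sym(V')\oo\det V'
\]
as a representation of $T\times Q$. On the summand involving $\Sym^m(V')$ the weights of $\lambda$ are $\leq-m$, and the degrees are $\geq-m-c$.

Let $\mathfrak p$ be the Lie algebra of $P_\sigma$, with nilradical $\mathfrak u$. Filter the de Rham complex in \eqref{E:H} by its terms. We find that $(E\oo\ch_\sigma)^G$ is a finite extension of shifts of the complexes
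\[
R\Gamma\big(P_\sigma,\;E\oo\textstyle\bigwedge^j(\mathfrak g/\mathfrak p)^*\oo H^c\big).
\]
Each of these is computed by the invariants of the Levi subgroup in the cochain complex of $\mathfrak u$. Hence the cohomology of $(E\oo\ch_\sigma)^G$ is a subquotient of the part of $\lambda$-weight zero in
\begin{equation}\label{E:weights}
\textstyle\bigwedge^\bullet\mathfrak u^*\oo\bigwedge^\bullet(\mathfrak g/\mathfrak p)^*\oo E\oo H^c.
\end{equation}
The first three factors are finite-dimensional and of degree zero. So only finitely many values of $m$ contribute, and the degrees are bounded below. In setting (B) the argument is the same, with $\mathfrak u=\mathfrak g/\mathfrak p=0$.
\end{proof}

\begin{lemma}\label{L:rigid}
Two degree-bounded objects $N$ and $N'$ with $\Gamma_\cn N\cong\Gamma_\cn N'$ are isomorphic.
\end{lemma}

\begin{proof}
We claim that, for $C'$ degree-bounded and $C$ arbitrary, the map
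\begin{equation}\label{E:complete}
\Hom(C,C')\la\Hom(\Gamma_\cn C,C')
\end{equation}
is bijective. Choose generators of $\mathfrak m$ that are eigenvectors for $Q$. The \v Cech complex shows that the cone of $\Gamma_\cn C\to C$ is a finite extension of shifts of objects $C[1/g]$, where $g\in A^G$ is an eigenvector of positive degree. Let $\theta$ be the character of $Q$ by which $g$ transforms. Maps from $C[1/g]$ to $C'$ are the same as maps from $C$ to the homotopy limit of
\[
\cdots\xrightarrow{\;g\;}C'\oo\theta^2\xrightarrow{\;g\;}C'\oo\theta\xrightarrow{\;g\;}C'.
\]
The vector bundles $A\oo E$, with $E$ an irreducible representation of the linearly reductive group $G\times Q$, generate $\D(\cx)$. Tensoring with $\theta$ raises degrees and $C'$ is degree-bounded, so $\RHom(A\oo E,C'\oo\theta^n)=0$ for $n\gg0$. The homotopy limit therefore vanishes, and the claim follows.

By \eqref{E:complete}, the composite $\Gamma_\cn N\cong\Gamma_\cn N'\to N'$ extends to a map $N\to N'$, and this map induces the given isomorphism on $\Gamma_\cn$. Its cone $C$ is degree-bounded and satisfies $\Gamma_\cn C=0$. Applying \eqref{E:complete} with $C'=C$ gives $\Hom(C,C)=0$.
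\end{proof}

\begin{prop}\label{P:linear}
There is an isomorphism $\fs_f\cong\St_V$ in $\D(\cx)$.
\end{prop}

\begin{proof}
Let $\omega_A=A\oo\det V^*[\dim V]$ and $\omega_{A^G}$ be the equivariant dualizing complexes. The group $G\times Q$ acts trivially on the determinant of its Lie algebra, so
\[
\omega_\cx\cong\omega_A[-\dim G-\dim Q],\qquad\omega_\cy\cong\omega_{A^G}[-\dim Q].
\]
Since $\omega_A$ is invertible, it suffices to prove that
\[
N=\St_V\oo\omega_A[-\dim G]\qquad\text{and}\qquad N'=f^\times\omega_{A^G}
\]
are isomorphic. The first is degree-bounded by Lemma~\ref{L:bounded}. So is the second, because
\[
(E\oo N')^G\cong\RHom_{A^G}\big((E^*\oo A)^G,\omega_{A^G}\big)
\]
has finitely generated total cohomology.

Write $(-)^\vee$ for the graded $k$-dual. Graded local duality gives equivariant isomorphisms $\Gamma_0\omega_A\cong A^\vee$ and $\Gamma_{\mathfrak m}\omega_{A^G}\cong(A^G)^\vee$. By Lemma~\ref{L:null},
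\[
\Gamma_\cn N\cong\Gamma_0\omega_A\cong A^\vee.
\]
The complex $\Gamma_{\mathfrak m}\co_\cy$ has finite Tor-dimension, and its pullback is $\Gamma_\cn\co_\cx$. By Lemma~\ref{L:chi},
\[
\Gamma_\cn N'\cong f^\times\Gamma_{\mathfrak m}\omega_{A^G}\cong f^\times\big((A^G)^\vee\big)\cong A^\vee.
\]
The last isomorphism holds because both sides represent the functor that sends $F$ to the dual of $F^{G\times Q}$. Lemma~\ref{L:rigid} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
For (i), apply Proposition~\ref{P:linear} with $Q=\gm$ acting by scalars. Pull back along the smooth affine map $\Spec A^G\to\cy$, and then restrict along the closed immersions $\Spec R\subset V$ and $\Spec R^G\subset\Spec A^G$. Both steps preserve $\fs$, by Theorem~\ref{T:formal}(iv).

For (ii), take $Q=\gm\times\gm$, with the first factor acting by scalars and the second through the grading of $R$. Forget the first factor and restrict to $\Spec R$ as before. This proves that $\St_V$ restricts to the complex $\fs$ of the map
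\[
[\Spec R/G\times\gm]\la[\Spec R^G/\gm].
\]
As $R^G$ is generated in degree one, $\Proj R^G$ is an open substack of the target. Its inverse image is $X$. One more application of Theorem~\ref{T:formal}(iv) finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:inv}]
The dualizing complex of $[\Spec R/G]$ is $\omega_R[-\dim G]$. Combine Theorem~\ref{T:formal}(ii) with Theorem~\ref{T:main}(i).
\end{proof}

\section{The topological formula}

Let $X$ be a stack over $\CC$ with structure map $a$. In this section $\mathcal D\text{-mod}(X)$ is the DG category of right $\mathcal D$-modules, and $\mathbf w_X=a^!\CC$.

\begin{reminder}\label{R:DG}
The following is proved in \cite[Sections~3 and 6--9]{DG}.
\begin{rlist}
\item The category $\mathrm{IndCoh}(X)$ is compactly generated by $\Dc(X)$, and its bounded-below part is $\D^+(X)$. The forgetful functor $\mathrm{oblv}:\mathcal D\text{-mod}(X)\to\mathrm{IndCoh}(X)$ has a left adjoint $\mathrm{ind}$. The objects $\mathrm{ind}(F)$, with $F\in\Dc(X)$, are compact generators.
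\item Renormalized de Rham cohomology is a continuous functor $a_\blacktriangle$, and $a_\blacktriangle\mathrm{ind}(F)\cong R\Gamma(X,F)$ for $F\in\Dc(X)$.
\item We have $\mathcal D\text{-mod}(X\times X)=\mathcal D\text{-mod}(X)\oo\mathcal D\text{-mod}(X)$. The pairing $a_\blacktriangle(M\oo^!M')$ makes $\mathcal D\text{-mod}(X)$ self-dual, with unit $\Delta_*\mathbf w_X$. The functor dual to $a_\blacktriangle$ is $a^!$.
\end{rlist}
\end{reminder}

\begin{proof}[Proof of Theorem~\ref{T:top}]
Since $a$ is quasi-proper, (i) and (ii) show that $a_\blacktriangle$ preserves compact objects. It therefore has a continuous right adjoint. Let $W$ be the value of this adjoint at $\CC$. For $F\in\Dc(X)$,
\[
\RHom(F,\mathrm{oblv}\,W)\cong\big(a_\blacktriangle\mathrm{ind}(F)\big)^*\cong R\Gamma(X,F)^*\cong\RHom(F,a^\times\CC).
\]
An object of $\mathrm{IndCoh}(X)$ is determined by the functor it represents on $\Dc(X)$, and hence $\mathrm{oblv}\,W\cong a^\times\CC$.

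Now dualize the adjunction, as in \cite{Gaitsgory}. This shows that $a_\blacktriangle(W\oo^!-)$ is left adjoint to $a^!$. Tensoring with the identity of $\mathcal D\text{-mod}(X)$, we see that $p_2^!$ has the left adjoint
\[
p_{2!}=a_\blacktriangle(W\oo^!-)\oo\mathrm{id}.
\]
Evaluate this at the unit $\Delta_*\mathbf w_X$. By the triangle identity for a duality, the result is $W$. Finally $\Delta_*\mathbf w_X$ is regular holonomic. On such objects the left adjoint of $p_2^!$ is the usual direct image with compact supports, which preserves regular holonomicity of the cohomology sheaves.
\end{proof}

\appendix
\section{Some examples}

\begin{example}
We return to \cite[Example~A.2]{Neeman}. Here $\gm$ acts on $\Spec k[x,y]$ with weights $-1$ and $1$, and $f$ is the map to $\Spec k[t]$, where $t=xy$. The fan has two rays, whose attracting loci are the two axes. Theorem~\ref{T:main} gives
\[
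\fs_f=\Cone\big(\Gamma_{x=0}\co\oplus\Gamma_{y=0}\co\to\co\big)\cong k[x^{\pm1},y]+k[x,y^{\pm1}]\subset k[x^{\pm1},y^{\pm1}].
\]
The map $f$ is flat and $f^!\co\cong\co$. So $f^\times E\cong\fs_f\oo f^*E$ for every unbounded complex $E$.

Let $u$ be the inclusion of the open substack $x\neq0$, which $f$ maps isomorphically to the line. Then $u^*\fs_f=k[t^{\pm1}]$, and
\[
u^*f^\times E\cong E[1/t].
\]
Neeman computed that $u^*f^\times$ kills the skyscraper sheaf at the origin, although $fu$ is an isomorphism. The formula gives the reason: the point of this open substack over $t=0$ is not polystable.
\end{example}

\begin{example}
Let $G=\mathrm{SL}_2$ act on its Lie algebra. The fan has one ray $\sigma$, and $q_\sigma$ is the Grothendieck--Springer map. Its fibre is two points over a regular semisimple element, one point over a nonzero nilpotent element, and $\mathbb P^1$ over zero. So the fibres of $\St_V$ are $\CC[1]$, $0$ and $\CC[3]$ respectively. This agrees with Theorem~\ref{T:gms}, since the polystable points have stabilizers of dimensions $1$ and $3$.
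\end{example}

\begin{example}
The extra terms in $\St_V$ are invisible to representations with small weights. In setting (A), let $E$ be a representation such that every weight $\mu$ of $E$ and every cocharacter $\lambda\neq0$ satisfy
\[
-\langle\lambda,\mu\rangle<\sum_{\chi}\max(\langle\lambda,\chi\rangle,0)-\sum_{\alpha}\max(\langle\lambda,\alpha\rangle,0).
\]
Here $\chi$ runs over the weights of $V$, with multiplicity, and $\alpha$ over the roots. Replace $E$ by $E^*\oo\det V^*$ in \eqref{E:weights}. For $\sigma\neq0$, all the weights of $\lambda$ there are then negative. So only the term $\ch_0$ contributes to Corollary~\ref{C:inv}, and
\[
\RHom_{A^G}\big((E\oo A)^G,\omega_{A^G}\big)\cong(E^*\oo\det V^*\oo A)^G[\dim V-\dim G].
\]
The right side has a single cohomology module, so $(E\oo A)^G$ is Cohen--Macaulay. This recovers a criterion of Van den Bergh \cite{VdB91}. For larger weights, Corollary~\ref{C:inv} says exactly what has to be added.
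\end{example}

\begin{thebibliography}{99}

\bibitem{Alper} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013), 2349--2402.

\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem{AB} D.~Arinkin and R.~Bezrukavnikov, \emph{Perverse coherent sheaves}, Mosc. Math. J. \textbf{10} (2010), 3--29.

\bibitem{AF} L.~L.~Avramov and H.-B.~Foxby, \emph{Ring homomorphisms and finite Gorenstein dimension}, Proc. London Math. Soc. \textbf{75} (1997), 241--270.

\bibitem{Beraldo} D.~Beraldo, \emph{Deligne--Lusztig duality on the stack of local systems}, arXiv:1906.00934.

\bibitem{CFH} L.~W.~Christensen, A.~Frankild and H.~Holm, \emph{On Gorenstein projective, injective and flat dimensions---a functorial description with applications}, J. Algebra \textbf{302} (2006), 231--279.

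\bibitem{DG} V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013), 149--294.

\bibitem{Foxby} H.-B.~Foxby, \emph{Injective modules under flat base change}, Proc. Amer. Math. Soc. \textbf{50} (1975), 23--27.

\bibitem{Gaitsgory} D.~Gaitsgory, \emph{Functors given by kernels, adjunctions and duality}, J. Algebraic Geom. \textbf{25} (2016), 461--548.

\bibitem{HNR} J.~Hall, A.~Neeman and D.~Rydh, \emph{One positive and two negative results for derived categories of algebraic stacks}, J. Inst. Math. Jussieu \textbf{18} (2019), 1087--1111.

\bibitem{HR} J.~Hall and D.~Rydh, \emph{Perfect complexes on algebraic stacks}, Compos. Math. \textbf{153} (2017), 2318--2367.

\bibitem{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{$D$-modules, perverse sheaves, and representation theory}, Progr. Math. 236, Birkh\"auser, 2008.

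\bibitem{KN} G.~Kempf and L.~Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732, Springer, 1979, 233--243.

\bibitem{Knop} F.~Knop, \emph{Der kanonische Modul eines Invariantenrings}, J. Algebra \textbf{127} (1989), 40--54.

\bibitem{Lipman} J.~Lipman, \emph{Notes on derived functors and Grothendieck duality}, Lecture Notes in Math. 1960, Springer, 2009, 1--259.

\bibitem{Neeman92} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology \textbf{31} (1992), 519--532.

\bibitem{Neeman} A.~Neeman, \emph{An improvement on the base-change theorem and the functor $f^!$}, Bull. Iranian Math. Soc. \textbf{49} (2023); numbering as in arXiv:1406.7599.

\bibitem{Nironi} F.~Nironi, \emph{Grothendieck duality for Deligne--Mumford stacks}, arXiv:0811.1955.

\bibitem{Noden} I.~Noden, \emph{Serre functors and local duality for affine quotients}, arXiv:2605.21290.

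\bibitem{Stanley} R.~P.~Stanley, \emph{Linear Diophantine equations and local cohomology}, Invent. Math. \textbf{68} (1982), 175--193.

\bibitem{VdB91} M.~Van den Bergh, \emph{Cohen--Macaulayness of modules of covariants}, Invent. Math. \textbf{106} (1991), 389--409.

\bibitem{VdB99} M.~Van den Bergh, \emph{Local cohomology of modules of covariants}, Adv. Math. \textbf{144} (1999), 161--220.

\end{thebibliography}
\end{document}
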